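\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\swapnumbers
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\def\RR{\mathbf{R}}
\def\ZZ{\mathbf{Z}}
\def\QQ{\mathbf{Q}}
\def\PP{\mathbf{P}}
\def\E{\mathscr{E}}
\def\F{\mathscr{F}}
\def\G{\mathscr{G}}
\def\M{\mathscr{M}}
\def\O{\mathscr{O}}
\def\V{\mathscr{V}}
\def\g{\mathfrak{g}}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}

\begin{document}

\title[Lattices acting on $p$-adic manifolds]{Boundedness and Integrality for Higher Rank Lattices\\ Acting on $p$-Adic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every analytic action of a lattice in a higher rank simple Lie group on a compact manifold over a non-Archimedean local field has bounded derivatives, and hence preserves an ultrametric. The dimension is arbitrary and no invariant measure is assumed. This is the non-linear form of the non-Archimedean case of Margulis' superrigidity theorem. It follows that when such a lattice acts on a smooth complex projective variety, all multipliers are algebraic units.
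\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boundedness}
Let $\Gamma$ be a lattice in a simple Lie group of real rank at least two. Margulis' superrigidity theorem has two halves~\cite[VII]{Margulis}. Over $\RR$ or $\mathbf C$, the representations of $\Gamma$ are governed by those of the Lie group. Over a non-Archimedean local field, they are all bounded.

Zimmer's programme asks how much of this survives when linear groups are replaced by groups of diffeomorphisms of compact manifolds; see~\cite{Fisher}. Work on it has concentrated on the first half, that is, on real manifolds. The second half leads to the following problem: \emph{is every analytic action of $\Gamma$ on a compact $p$-adic manifold bounded?} We show that the answer is yes, in every dimension and over every non-Archimedean local field.

\subsection{Integrality}
In Margulis' proof of arithmeticity, boundedness at the non-Archimedean places is what makes traces integral~\cite[IX]{Margulis}. The same reasoning now applies to non-linear actions. If $\Gamma$ acts on a smooth complex projective variety, then the eigenvalues of the derivative of any element at any of its fixed points are algebraic units. The point need not have a finite $\Gamma$-orbit, so there is no linear representation to which one could apply the classical theorem.

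\subsection{Comments}
(a)~We do not know a printed formulation of the problem in this generality. The closest work is that of Cantat--Xie~\cite{CX}, who obtain lower bounds on $d$ for actions of arithmetic groups on $\ZZ_p^d$ by Tate-analytic maps; see also~\cite{Abboud}. Such actions are isometric by definition. Our theorem shows that every analytic action is virtually of this kind.

\smallskip

(b)~Zimmer's cocycle superrigidity~\cite{Zimmer} shows that the derivative is \emph{measurably} bounded when an invariant probability measure is given. On real manifolds, Brown--Fisher--Hurtado~\cite{BFH1,BFH2,BFH3} obtain invariant metrics in small dimension. They produce invariant measures with the non-resonance criterion of Brown--Rodriguez Hertz--Wang~\cite{BRHW}. Gonen Cohen~\cite{GC} treats $p$-adic lattices acting on real manifolds, again in small dimension. The main point below is to obtain invariant measures with no bound on the dimension, hence in the presence of resonances.

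\smallskip

(c)~The outer frame of the proof, namely averaging followed by strong property~(T), is that of~\cite{BFH1}. The core is a shearing argument in the manner of Ratner~\cite{Ratner}. A large unipotent element shears nearby points of $G/\Gamma$, but we show that it cannot shear a non-Archimedean fibre. At the level of jets, this comes from the finite-dimensional spaces of functions used in Margulis' proof of superrigidity. The points to be sheared are supplied by an entropy argument close to Ledrappier's invariance principle~\cite{Ledrappier,AV}. Our use of jets is modelled on non-stationary normal forms~\cite{GK}, and the passage from one root to the next resembles the high entropy method~\cite{EK}.

\section{Definitions and Statements of Results}

\subsection{}\label{sec_setting}
Throughout, $G$ is a connected simple real Lie group with finite centre and real rank at least two, and $\Gamma<G$ is a lattice. We write $\ell$ for the word length given by a finite symmetric generating set of $\Gamma$.

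We fix a non-Archimedean local field $F$ of any characteristic, with ring of integers $\O$ and value group $q^{\ZZ}$. A map is \emph{analytic} if it is locally given by convergent power series. A self-map of $\O^d$ is \emph{Tate-analytic} if it is given by one power series whose coefficients lie in $\O$ and tend to zero.

A compact analytic $F$-manifold $M$ of dimension $d\geq1$ is a finite disjoint union of balls~\cite{Serre}. We therefore regard $M$ as a finite union of closed unit balls in $F^d$, with the maximum norm. Any two such presentations are bi-Lipschitz equivalent.

\subsection{}\label{sec_main}
Here is the main result.

\begin{thm*}
Let $\Gamma$ act on a compact analytic $F$-manifold $M$ by analytic diffeomorphisms. Then
$$\sup_{\gamma\in\Gamma,\ m\in M}\|D\gamma(m)\|<\infty .$$
Moreover:
\begin{itemize}
\item[(i)] $\Gamma$ preserves an ultrametric bi-Lipschitz equivalent to the given one. In particular, its closure in the homeomorphism group of $M$ is profinite.
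\item[(ii)] There is a partition of $M$ into finitely many balls such that a finite index subgroup of $\Gamma$ preserves each ball and acts on it, after rescaling, by Tate-analytic maps.
\end{itemize}
\end{thm*}

\noindent\textbf{Remarks.} (a)~The action can be faithful, as for $\mathrm{SL}_n(\ZZ)$ on $\ZZ_p^n$.

\smallskip\noindent
(b)~Groups of analytic diffeomorphisms are in general far from bounded. Examples are $\mathrm{PGL}_n(F)$ on $\PP^{n-1}(F)$ and Thompson's group $V$ on $\ZZ_2$. In particular, the theorem fails for rank one lattices that map onto a free group.

\smallskip\noindent
(c)~We make no claim about actions of lower regularity, or about lattices in products with rank one factors.

\subsection{}\label{sec_cor}
The integrality statement is as follows.

\begin{cor*}
Let $\Gamma$ act by automorphisms on a smooth projective variety $W$ over an algebraically closed field $\Bbbk$. Let $\lambda$ be an eigenvalue of the derivative of some $\gamma\in\Gamma$ at a point of $W(\Bbbk)$ fixed by $\gamma$. Then $\lambda$ is an algebraic unit if $\Bbbk$ has characteristic zero, and a root of unity otherwise.
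\end{cor*}

\subsection{}\label{sec_meas}
Let $A<G$ be a maximal connected $\RR$-split torus. We view restricted roots as homomorphisms $A\to\RR$ and write $\Phi$ for the set of indivisible ones. For $\alpha\in\Phi$, put $A_\alpha=\ker\alpha$. Let $U_\alpha$ be the group generated by $\exp\g_\alpha$; its Lie algebra is $\g_\alpha\oplus\g_{2\alpha}$, and it commutes with $A_\alpha$. Let $U^+$ be the group generated by the $U_\alpha$ for $\alpha$ in some positive system.

Let $\nu$ be the invariant probability measure on $Y=G/\Gamma$. The \emph{suspension} of the action on $M$ is the $G$-space $X=(G\times M)/\Gamma$, a bundle over $Y$ with fibre $M$. A measure on $X$ is \emph{over $\nu$} if it projects to $\nu$. Most of our work goes into the next statement.

\begin{thm*}
Every $AU^+$-invariant probability measure on $X$ over $\nu$ is $G$-invariant. For such a measure, all Lyapunov exponents of $A$ along the fibres vanish.
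\end{thm*}

Its analogue for real manifolds is false, as flag manifolds show.

\subsection{}\label{sec_quoted}
We quote two theorems. The first is strong property~(T), due to Lafforgue~\cite{Lafforgue} and, in this generality, to de la Salle~\cite{dlS}.

\smallskip\noindent
(A)~\emph{There is $\eps>0$ with the following property. If $\pi$ is a representation of $\Gamma$ on a Hilbert space with $\|\pi(\gamma)\|=O(e^{\eps\ell(\gamma)})$, then some sequence in $\pi(\mathbf C[\Gamma])$ converges in norm to a projection onto the invariant vectors.}

\smallskip
The second is the main technical theorem of~\cite{BFH3} on the growth of continuous linear cocycles, in the one-dimensional case. We use it only when $\Gamma$ is not cocompact.

\smallskip\noindent
(B)~\emph{Let $\Gamma$ act by homeomorphisms on a compact metric space $Z$, and let $b\colon\Gamma\times Z\to\RR$ be a continuous cocycle such that $\max|b(\gamma,\cdot)|$ is not $o(\ell(\gamma))$. Then $(G\times Z)/\Gamma$ carries an $A$-invariant probability measure over $\nu$ for which the induced cocycle has non-zero mean at some element of $A$.}

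\section{Proofs}

Theorem~\ref{sec_meas} is proved in~\ref{sec_local}--\ref{sec_proofmeas}, Theorem~\ref{sec_main} in~\ref{sec_average}--\ref{sec_T}, and the corollary in~\ref{sec_proofcor}.

\subsection{}\label{sec_local}
There is $L>1$ such that, with $L_\gamma=L^{\ell(\gamma)}$, every $\gamma\in\Gamma$ is $L_\gamma$-Lipschitz and satisfies
\begin{equation}\label{eq_series}
\gamma(m+w)=\gamma m+\sum_{\mathbf i\neq0}a_{\mathbf i}w^{\mathbf i},\qquad |a_{\mathbf i}|\leq L_\gamma^{|\mathbf i|},
\end{equation}
for all $m\in M$ and $|w|<1/L_\gamma$. Indeed, this holds for the generators by compactness, and the ultrametric inequality shows that such constants multiply under composition.

Fix $k\geq1$. We identify $k$-jets of functions vanishing at a point $m$ with polynomials in $w$ of degree at most $k$ without constant term. They are normed by their largest coefficient. Pushing jets forward from $m$ to $\gamma m$ defines a linear cocycle $J(\gamma,m)$, and $\|J(\gamma,m)^{\pm1}\|\leq L_\gamma^k$. If $f'=J(\gamma,m)f$ and $|w|<1/L_\gamma$, then~\eqref{eq_series} gives
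\begin{equation}\label{eq_taylor}
\big|f'\big(\gamma(m+w)-\gamma m\big)-f(w)\big|\leq\|f'\|\,(L_\gamma|w|)^{k+1}.
\end{equation}
For $k=1$, the cocycle $J$ is dual to the derivative.

\subsection{}\label{sec_susp}
Let $|g|$ be the distance from $g$ to the identity for a right-invariant Riemannian metric on $G$. Put $h(y)=\min\{|g|:g\Gamma=y\}$, and choose a Borel lift $y\mapsto\tilde y$ realizing the minimum. This identifies $X$ with $Y\times M$, and
$$g(y,m)=(gy,\,c(g,y)m),\qquad c(g,y)=(\widetilde{gy})^{-1}g\,\tilde y\in\Gamma.$$
The function $h$ is $\nu$-integrable~\cite[VIII.1]{Margulis}, and $\Gamma$ is undistorted in $G$~\cite{LMR}. Since $h(gy)\leq h(y)+|g|$, there is $C_0$ with
\begin{equation}\label{eq_cocycle}
\log L_{c(g,y)}\leq C_0\big(1+|g|+h(y)\big).
\end{equation}
For $x=(y,m)$, we write $D(g,x)$ for the derivative of $c(g,y)$ at $m$, and $J(g,x)=J(c(g,y),m)$. If $x$ and $z$ lie in the same fibre, then $z-x\in F^d$ denotes the difference of their $M$-coordinates.

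Let $\M$ be the set of probability measures on $X$ over $\nu$; when $\Gamma$ is cocompact, let it instead consist of all probability measures. In both cases $\M$ is compact, convex and $G$-invariant. If $\mu\in\M$ is invariant under $a\in A$, set
$$\Lambda(a,\mu)=\lim_{t\to\infty}\frac1t\int\log^+\|D(a^t,x)\|\d\mu(x).$$
This is affine in $\mu$ and compatible with ergodic decomposition. It is unchanged when $\mu$ is translated by an element commuting with $a$. For $A$-invariant $\mu$ it is subadditive in $a$, and it vanishes identically if and only if all exponents vanish.

Finally, $\Lambda(a,\cdot)$ is upper semicontinuous. To see this, let $\psi$ be the function $\max(0,1+h(g\Gamma)-|g|)$, normalized so that $\sum_\gamma\psi(g\gamma)=1$. Measure a vector $w$ at the point $[g,m]\in X$ by
$$\exp\sum_\gamma\psi(g\gamma)\log|D\gamma^{-1}(m)w|.$$
This changes lengths by factors $e^{O(1+h)}$ and leaves $\Lambda$ unchanged. The integrands now form a subadditive sequence of continuous functions, each uniformly integrable over $\M$. Thus $\Lambda(a,\cdot)$ is an infimum of continuous functions.

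\subsection{}\label{sec_osel}
From here to the end of~\ref{sec_shear}, $\mu$ is an $A$-invariant, $A$-ergodic probability measure over $\nu$.

The multiplicative ergodic theorem holds over $F$~\cite{Raghunathan},~\cite[V.2]{Margulis}. For $a\in A$, it splits each of the cocycles $D$ and $J$ into subspaces $V_\lambda(x)$ with exponents $\lambda$. This splitting is equivariant under every element of $G$ that commutes with $a$ and preserves $\mu$. In particular, the exponents are constant.

Let $R\to\infty$ be an integer parameter. We say that an estimate containing $o(R)$ holds \emph{typically} if, for a suitable function $o(R)$, it holds on a set of points $x=(y,m)$ whose measure tends to~$1$. For fixed $C'$, the following hold typically and simultaneously for all integers $|t|,|t'|\leq C'R$:
\begin{itemize}
\item $h(a^ty)=o(R)$;
\item the projectors of the splitting at $a^tx$ have norm $e^{o(R)}$;
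\item $a^{t'-t}$ multiplies the norms of vectors in $V_\lambda(a^tx)$ by $e^{\lambda(t'-t)+o(R)}$.
\end{itemize}

Call $\alpha\in\Phi$ \emph{good} if $\mu$ is $U_\alpha$-invariant and every $A_\alpha$-invariant measurable function on $(X,\mu)$ is $U_\alpha$-invariant. We shall also use Mautner's lemma: if $U_\alpha$ preserves $\mu$ and $\alpha(a)\neq0$, then $a$-invariant functions are $U_\alpha$-invariant.

\subsection{}\label{sec_tilt}
\emph{Let $\alpha$ be good, $a\in A$ and $n_0\in U_\alpha$, and put $n_R=a^Rn_0a^{-R}$. Then for every $k$ we have $\|J(n_R,x)^{\pm1}\|\leq e^{o(R)}$ typically.}

Let $\pi(x)$ be one of the projectors of the splitting of $J$ for $a$. For $n\in U_\alpha$, put
$$P(n,x)=J(n,x)^{-1}\,\pi(nx)\,J(n,x).$$
For $b\in A_\alpha$ and $n'\in U_\alpha$, the cocycle identity gives, almost everywhere,
\begin{align*}
P(n,bx)&=J(b,x)\,P(n,x)\,J(b,x)^{-1},\\
P(n,n'x)&=J(n',x)\,P(nn',x)\,J(n',x)^{-1}.
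\end{align*}
Let $L^0$ be the space of measurable functions $U_\alpha\to F$ with local convergence in measure. Let $\E(x)\subseteq L^0$ be the $F$-span of the entries of $n\mapsto P(n,x)$. It is finite-dimensional, hence closed. We have $\E(bx)=\E(x)$, and $\E(n'x)$ is the right translate of $\E(x)$ by $n'$.

The distances from $\E(x)$ to the points of a countable dense subset of $L^0$ are measurable in $x$ and determine $\E(x)$. Since $\alpha$ is good, they are $U_\alpha$-invariant. Hence, for almost every $x$, the space $\E(x)$ is stable under a dense subgroup of $U_\alpha$, and so under all of $U_\alpha$. We obtain a continuous homomorphism from the connected group $U_\alpha$ to the totally disconnected group $\mathrm{GL}(\E(x))$. It must be trivial. Therefore $P(\cdot,x)$ is essentially constant.

By the second identity above, $\pi$ is then equivariant under $nn'^{-1}$ for almost every pair $(n,n')$. The elements under which $\pi$ is equivariant form a subgroup, so they make up all of $U_\alpha$. Now write
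$$J(n_R,x)=J(a^R,n_0a^{-R}x)\;J(n_0,a^{-R}x)\;J(a^{-R},x).$$
The three base points have law $\mu$. The middle factor respects the splitting and is typically $e^{o(R)}$ in norm, as is its inverse. On $V_\lambda$, the outer factors scale by $e^{\lambda R+o(R)}$ and $e^{-\lambda R+o(R)}$. The claim follows.

\subsection{}\label{sec_transport}
Keep this notation and let $s\in A_\alpha$. We turn the estimate on jets into an estimate on points.

\emph{There is $C\geq1$ such that, for all $0<\sigma\leq1$ and $C'>0$, the following holds for all $x$ in a set whose measure tends to $1$ as $R\to\infty$. If $z$ is in the fibre of $x$, if $0\leq T\leq C'R$ and if}
$$|s^tz-s^tx|\leq e^{-\sigma R}\quad(0\leq t\leq T),\qquad|s^Tz-s^Tx|\leq e^{-CR},$$
\emph{then $|n_Rz-n_Rx|\leq e^{-\sigma R/2}$.}

Write $n=n_R$; it commutes with $s$ and preserves $\mu$. Put $x_t=s^tx$ and
$$w_t=s^tz-s^tx,\qquad w_t^*=s^tnz-s^tnx.$$
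We have $|n|=O(R)$. By~\eqref{eq_cocycle}, there is $C_1$ independent of $\sigma$ and $C'$ such that, typically, the element of $\Gamma$ taking $x_t$ to $nx_t$ has $L_\gamma\leq e^{C_1R}$ for all $0\leq t\leq C'R$. Those taking $x_t$ to $x_{t+1}$, or $nx_t$ to $nx_{t+1}$, typically have $L_\gamma\leq e^{o(R)}$. Set $C=C_1+1$.

Let $\kappa$ be the largest absolute value of an exponent of $s$ for $D$. Choose $k$ with
\begin{equation}\label{eq_k}
(k+1)\sigma/2>\kappa C'+\sigma .
\end{equation}
In the splitting of the $k$-jet cocycle $J$ for $s$, let $\V$ be the sum of the $V_\lambda$ with $|\lambda|\leq\kappa$. It is equivariant under $s$ and $n$. Typically, for all $0\leq t,t'\leq C'R$:
\begin{itemize}
\item[(a)] every linear form of norm $1$ is the linear part of some $f\in\V(nx_t)$ with $\|f\|\leq e^{o(R)}$;
\item[(b)] $s^{t'-t}$ has norm at most $e^{\kappa C'R+o(R)}$ on $\V(x_t)$ and on $\V(nx_t)$;
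\item[(c)] $\|J(n,x_t)^{-1}\|\leq e^{o(R)}$.
\end{itemize}
Indeed, (b) follows from~\ref{sec_osel}. Taking the linear part is an equivariant surjection onto $1$-jets. It thus maps each $V_\lambda$ onto the space of $1$-jets with the same exponent, and this gives~(a) for $t=0$. For $t=0$, point~(c) is~\ref{sec_tilt}. To pass from $0$ to $t$ in~(a) and~(c), work in one $V_\lambda$ at a time and conjugate by $s^t$; the factors $e^{\pm\lambda t}$ cancel.

We now prove $|w_t^*|\leq e^{-\sigma R/2}$ by downward induction on $t$. First, $|w^*_T|\leq e^{C_1R-CR}=e^{-R}$. Assume the bound for $t+1,\dots,T$. Then $|w_t^*|\leq e^{-\sigma R/2+o(R)}$. Take a coordinate form whose value on $w_t^*$ has absolute value $|w_t^*|$, and lift it to $f$ as in~(a). The non-linear terms of $f(w^*_t)$ are smaller than $|w_t^*|$, so $|f(w_t^*)|=|w_t^*|$.

Transport $f$ by $J$ along the path
$$nx_t\to nx_{t+1}\to\dots\to nx_T\to x_T\to x_{T-1}\to\dots\to x_t .$$
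The result is $f_0=J(n,x_t)^{-1}f\in\V(x_t)$, and $\|f_0\|\leq e^{o(R)}$ by~(c). Apply~(b) to $f$ and to $f_0$. It shows that all the intermediate jets have norm at most $e^{\kappa C'R+o(R)}$. Evaluate each of them at the corresponding displacement $w^*_{t'}$ or $w_{t'}$. By~\eqref{eq_taylor} and~\eqref{eq_k}, the value changes at each step by at most
$$e^{\kappa C'R+o(R)}\big(e^{-\sigma R/2+o(R)}\big)^{k+1}\leq e^{-\sigma R}.$$
Therefore $|w_t^*|\leq\max\big(|f_0(w_t)|,e^{-\sigma R}\big)\leq e^{-\sigma R+o(R)}$, which completes the induction.

\subsection{}\label{sec_entropy}
We next prepare the construction of points to which~\ref{sec_transport} applies. Fix $\beta\in\Phi$, a one-parameter subgroup $u(t)=\exp(tE)$ with $E\in\g_\beta$, and an integer $N\geq2$. Let $s\in A$ satisfy $\beta(s)=-\log N$, so that $su(t)s^{-1}=u(t/N)$. We do not assume that $u$ preserves $\mu$.

Let $\Omega=\{0,\dots,N-1\}^{\ZZ}$ with the uniform Bernoulli measure, and put $\theta=\sum_{i\geq1}\omega_iN^{-i}$. The map
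$$S(x,\omega)=\big(sx,(\omega_{i-1})_i\big)$$
preserves the product measure on $X\times\Omega$. For $x=(y,m)$, write $u(-\theta)x=(\bar y,\bar m)$. Let $\F_0$ be the $\sigma$-algebra generated by $\bar y$ and the $\omega_i$ with $i\leq0$, and let $\F_j=S^j\F_0$. One has $\bar y\circ S=s\,u(-\omega_0)\bar y$. Hence $\F_{j+1}$ is generated by $\F_j$ and $\omega_{j+1}$, and the $\F_j$ increase to the $\sigma$-algebra $\F_\infty$ generated by $(y,\omega)$. Since $u$ preserves $\nu$, the point $\bar y$ is independent of $\omega$. Thus $\omega_1,\omega_2,\dots$ are independent of $\F_0$.

For a partition $\xi$ of $X\times\Omega$, write $\xi_t=S^{-t}\xi$, and let $\xi_I$ be the join of the $\xi_t$ with $t\in I$.

\emph{Let $\xi$ have finite entropy and let $\eta>0$. There is $j\geq0$ such that $\G=\F_0\vee\xi_{[j,\infty)}$ has the following property. For every partition $\zeta$ of finite entropy and every $R$, there is $T$ with}
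\begin{equation}\label{eq_entropy}
R\leq T\leq R+H(\zeta)/\eta,\qquad H(\omega_1\mid\G\vee\zeta_T)\geq\log N-2\eta .
\end{equation}

The first step is a version of a lemma of Rokhlin~\cite{Rokhlin}. Put $h_0=H(\xi\mid\xi_{[1,\infty)}\vee\F_\infty)$. For any $j$ and $p$, the chain rule and stationarity give
\begin{align*}
p(\log N+h_0)&\leq H\big(\omega_1,\dots,\omega_p,\ \xi_{[j-p,j)}\mid\F_0\big)\\
&=\sum_{i=0}^{p-1}H\big(\omega_1,\xi_{j-1}\mid\F_0\vee\xi_{[j,j+i)}\big).
\end{align*}
Divide by $p$ and let $p\to\infty$. We get
$$\log N+h_0\leq H\big(\omega_1\mid\F_0\vee\xi_{[j,\infty)}\big)+H\big(\xi\mid\F_j\vee\xi_{[1,\infty)}\big).$$
The last term tends to $h_0$ as $j\to\infty$. So we can choose $j$ with $H(\omega_1\mid\G)\geq\log N-\eta$.

Next, $S\G$ contains $\G$ and makes $\omega_1$ measurable. By the symmetry of mutual information,
$$H(\omega_1\mid\G)-H(\omega_1\mid\G\vee\zeta_T)\leq H(\zeta\mid S^T\G)-H(\zeta\mid S^{T+1}\G).$$
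The right-hand sides are non-negative and their sum over $T$ is at most $H(\zeta)$. This gives~\eqref{eq_entropy}.

\subsection{}\label{sec_pairs}
\emph{Given $\eta>0$ and $C\geq1$, there are $0<\sigma\leq1$ and $C'$ with the following property. For all large $R$, there are an integer $T\in[R,C'R]$ and random variables $x,x'\in X$ and $\theta,\theta'\in[0,1]$ such that:
\begin{itemize}
\item[(a)] $x$ and $x'$ have law $\mu$, and $z=u(\theta-\theta')x'$ lies in the fibre of $x$;
\item[(b)] the law of $(x,\theta,\lfloor N\theta'\rfloor)$ is within $\sqrt\eta$, in total variation, of the product of $\mu$ with two uniform measures;
\item[(c)] with probability at least $1-2\eta$, we have $|s^tz-s^tx|\leq e^{-\sigma R}$ for $R\leq t\leq T$, and $|s^Tz-s^Tx|\leq e^{-CR}$;
\item[(d)] if $s$ has no negative exponent for $D$, then $|z-x|\leq\eta$ with probability at least $1-2\eta$.
\end{itemize}}

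Suppose that $(x,\omega)$ and $(x',\omega')$ lie in the same atom of $\F_0$. Then $z=u(\theta-\theta')x'$ lies in the fibre of $x$. Their images under $S^t$, for $t\geq0$, again lie in one atom of $\F_0$, and the point playing the role of $z$ is then $s^tz$. By~\eqref{eq_cocycle}, there is $C_2$ such that $|z-x|\leq e^{C_2(1+h(y))}|\bar m'-\bar m|$.

Given $X_0\subseteq X$ and an integrable function $p\colon X_0\to[0,\infty)$, define a partition of $X\times\Omega$ as follows. One atom is $(X\smallsetminus X_0)\times\Omega$. Over $X_0$, record the integer $p'=\lceil p(x)+C_2(1+h(y))\rceil$ and the ball of radius $e^{-p'}$ containing $\bar m$. The entropy of this partition is $O(1+\int p\d\mu)$. If our two points also lie in the same atom of it, and $x\in X_0$, then $|z-x|\leq e^{-p(x)}$.

Let $\zeta$ be the partition given by $X_0=X$ and $p=CR$. Then $H(\zeta)=O(R)$, so we can fix $C'$ with $R+H(\zeta)/\eta\leq C'R$.

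We define $\xi$ by Ma\~n\'e's device~\cite{Mane}. Choose $0<\lambda_0\leq1$ such that the negative exponents of $s$ for $D$ are at most $-\lambda_0$. Choose $\eps<\min(\lambda_0/2,1/(4C'))$. Use the Lyapunov norm
$$|w|_x=\max_\lambda\ \sup_{t\in\ZZ}\ |D(s^t,x)w_\lambda|\,e^{-\lambda t-\eps|t|},$$
where the $w_\lambda$ are the components of $w$ in the splitting. By the usual tempering, there is a measurable function $K$ with
$$|w|\leq|w|_x\leq K(x)|w|,\qquad L_{c(s,y)}\leq K(x),\qquad K(s^{\pm1}x)\leq e^\eps K(x).$$
Put $\rho=e^{-2}K^{-3}$. Choose $K_0$ such that $X_0=\{K\leq K_0\}$ has measure greater than $1-\eta$. Let $\tau$ be the first return time of $s$ to $X_0$, and set
$$p(x)=2+3\log K_0+\sum_{0\leq i<\tau(x)}\big(3\eps+\log L_{c(s,s^iy)}\big).$$
This function is integrable on $X_0$ by Kac's formula. If $x\in X_0$ and $|z-x|\leq e^{-p(x)}$, then $|s^iz-s^ix|\leq\rho(s^ix)$ for $0\leq i<\tau(x)$. Let $\xi$ be the partition given by $X_0$ and $p$. It does not depend on $R$.

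Take $j$, $\G$ and $T$ from~\ref{sec_entropy}. Let $(x,\omega)$ and $(x',\omega')$ have the product law and be conditionally independent given $\G\vee\zeta_T$. Then (a) holds. Point~(b) follows from~\eqref{eq_entropy} and Pinsker's inequality.

Put $w_t=s^tz-s^tx$ and $|\cdot|_t=|\cdot|_{s^tx}$. We have $|w_T|\leq e^{-CR}$. Assume $s^jx\in X_0$, which has probability greater than $1-\eta$. Then $|w_t|\leq\rho(s^tx)$ for all $t\geq j$. By~\eqref{eq_series},
$$|w_{t+1}-D(s,s^tx)w_t|_{t+1}\leq e^{-\lambda_0}|w_t|_t\qquad(t\geq j).$$
Write $w_t=w_t^-+w_t^+$, where $w_t^-$ collects the components with negative exponent. In the Lyapunov norm, $D$ multiplies the length of $w^-_t$ by at most $e^{-\lambda_0+\eps}$, and that of $w_t^+$ by at least $e^{-\eps}$. The ultrametric inequality now leaves two cases for $j\leq t\leq T$.

If $|w_t^+|_t\geq|w_t^-|_t$, this inequality persists at all later times, and the norm is multiplied by at least $e^{-\eps}$ at each step. So
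$$|w_t|\leq e^{\eps T}|w_T|_T\leq K(x)e^{2\eps T-CR}\leq K(x)e^{-R/2}.$$
Otherwise the opposite inequality has held since time $j$, and
$$|w_t|\leq e^{-\lambda_0(t-j)/2}|w_j|_j\leq e^{-\lambda_0(t-j)/2}.$$
This proves (c) with $\sigma=\lambda_0/3$. If there is no negative exponent, the first case applies at $t=j$. Since $j$ does not depend on $R$, we obtain~(d).

\subsection{}\label{sec_shear}
We can now produce invariance.

\emph{(i) Let $\alpha$ be good. Let $\beta\in\Phi$ be non-orthogonal to $\alpha$ and such that $\{\alpha,\beta\}$ is a basis of the system of roots lying in their span. Then the reflection $\delta$ of $\beta$ with respect to $\alpha$ is good.}

\emph{(ii) If $\alpha\in\Phi$ and $\Lambda(\cdot,\mu)$ vanishes on $A_\alpha$, then $\mu$ is $G$-invariant.}

For (i), take an $\mathfrak{sl}_2$-triple $(E_+,E_0,E_-)$ with $E_\pm\in\g_{\pm\alpha}$ and $\exp E_0\in A$. Put $n_0=\exp E_+$. Then $n_0=\exp(E_-)\,r\exp(E_-)$, where $r$ normalizes $A$ and represents the reflection in $\alpha$. For $a=\exp(t_0E_0)$ with $t_0>0$, it follows that
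\begin{equation}\label{eq_bruhat}
n_R=a^Rn_0a^{-R}=k_R\,r\,a^{-2R}k_R,\qquad k_R=a^R\exp(E_-)a^{-R}\longrightarrow e .
\end{equation}
Let $u(t)=\exp(tE)$ with $E\in\g_\beta$, and put $v(t)=ru(t)r^{-1}$. Given $N$, choose $t_0$ and $s\in A_\alpha$ with $\beta(a^2)=\beta(s)=-\log N$. This is possible because $\beta(\exp E_0)<0$. Since $\beta-\alpha$ is not a root, $k_R$ commutes with $u$. Hence the element $g=n_Rs^R$, which preserves $\mu$, satisfies
$$g\,u(t)\,g^{-1}=k_R\,v(t)\,k_R^{-1}.$$

Take $C$ from~\ref{sec_transport}, fix $\eta$, and take the random points of~\ref{sec_pairs}. Apply~\ref{sec_transport} to $s^Rx$ and $s^Rz$, with $T-R$ in place of $T$. For large $R$ we get, with probability at least $1-3\eta$,
$$|s^Rz-s^Rx|\leq e^{-\sigma R},\qquad|gz-gx|\leq e^{-\sigma R/2}.$$
We also have
$$s^Rx'=u\big((\theta'-\theta)N^{-R}\big)s^Rz,\qquad gx'=k_R\,v(\theta'-\theta)\,k_R^{-1}gz .$$
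So, outside an event of probability $O(\eta)$, the point $s^Rx'$ becomes arbitrarily close to $s^Rx$ as $R\to\infty$, and $gx'$ to $v(\theta'-\theta)gx$.

Let $\varphi\in C_c(X)$, and let $f$ be bounded, measurable and $U_\alpha$-invariant. Almost surely $f(gx')=f(s^Rx')$ and $f(gx)=f(s^Rx)$. Both $s^Rx$ and $s^Rx'$ have law $\mu$, so Lusin's theorem gives $\limsup_R\mathbf E|f(gx')-f(gx)|=O(\eta)$. Consequently, for large $R$,
$$\int\varphi f\d\mu=\mathbf E\big[\varphi(gx')f(gx')\big]=\mathbf E\big[\varphi(v(\theta'-\theta)gx)f(gx)\big]+O(\eta).$$
Now use~\ref{sec_pairs}(b), and let $\eta\to0$ and then $N\to\infty$. Note that $v$ does not depend on $N$. We obtain
$$\int\varphi f\d\mu=\int_0^1\!\!\int_0^1\!\!\int\varphi\big(v(\theta'-\theta)x\big)f(x)\d\mu(x)\d\theta\d\theta'.$$
The same holds with $\varphi\circ v(t)$ in place of $\varphi$. Thus the bounded continuous function $t\mapsto\int\varphi(v(t)x)f(x)\d\mu(x)$ equals its convolution with a probability density. It is constant by the Choquet--Deny theorem~\cite{CD}. In other words, $f\mu$ is $v$-invariant.

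As $E$ ranges over $\g_\beta$, the groups $v$ generate $U_\delta$. Taking $f=1$ shows that $\mu$ is $U_\delta$-invariant. It then follows that every $U_\alpha$-invariant function is $U_\delta$-invariant. By Mautner's lemma, $A_\delta$-invariant functions are $U_\alpha$-invariant. So $\delta$ is good.

For (ii), let $\beta\neq\pm\alpha$ and choose $s\in A_\alpha$ with $\beta(s)=-\log N$. All exponents of $s$ vanish. Repeat the last computation with $g=e$, $v=u$ and $f=1$, using~\ref{sec_pairs}(d). It shows that $\mu$ is $U_\beta$-invariant. The root spaces $\g_\beta$ with $\beta\neq\pm\alpha$ generate a non-zero ideal of $\g$, so $\mu$ is $G$-invariant.

\subsection{}\label{sec_proofmeas}
We prove Theorem~\ref{sec_meas}. By Mautner's lemma, the $A$-ergodic components of the measure are $U^+$-invariant. They are over $\nu$ because $\nu$ is $A$-ergodic. So we may assume that the measure $\mu$ is $A$-ergodic.

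There is a good root. Indeed, let $\alpha,\beta$ be non-orthogonal simple roots, and let $\delta$ be the reflection of $\beta$ with respect to $\alpha$. This is a positive root. By Mautner's lemma, an $A_\delta$-invariant function is invariant under $U_\alpha$ and $U_\beta$. The group they generate contains $U_\delta$, because a power of $\mathrm{ad}\,E_+$ maps $\g_\beta$ onto $\g_\delta$.

Consider a plane in which the roots form an irreducible system of rank two. If a root $\alpha$ of this plane is good, then by~\ref{sec_shear}(i) so are its two neighbours in the circular order. Hence all elements of $\Phi$ in the plane are good. Any two non-orthogonal roots lie in such a plane, and the root system of $G$ is irreducible. So all roots are good, and $\mu$ is $G$-invariant.

Finally, combine~\ref{sec_tilt} for $k=1$ with~\eqref{eq_bruhat}. As $\mu$ is $G$-invariant, we get $\|D(a^{-2R},x)\|\leq e^{o(R)}$ typically, that is, $\Lambda(a^{-1},\mu)=0$. As $\alpha$ and $t_0$ vary, these elements generate $A$ as a semigroup. Hence $\Lambda(\cdot,\mu)=0$.\qed

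\subsection{}\label{sec_average}
\emph{We have $\log\max_m\|D\gamma(m)\|=o(\ell(\gamma))$.}

Assume the contrary. Then there is an $A$-invariant $\mu\in\M$ with $\Lambda(\cdot,\mu)\neq0$. If $\Gamma$ is not cocompact, apply~\ref{sec_quoted}(B) to
\begin{equation}\label{eq_b}
Z=M\times\PP^{d-1}(F),\qquad b\big(\gamma,(m,[w])\big)=\log\frac{|D\gamma(m)w|}{|w|},
\end{equation}
and project the resulting measure to $X$. If $\Gamma$ is cocompact, the Cartan decomposition gives $a\in A$ such that $\sup_x\log^+\|D(a^t,x)\|$ is not $o(t)$. The variational principle for continuous subadditive sequences~\cite{Schreiber} then gives an $a$-invariant measure with $\Lambda(a,\cdot)>0$. We make it $A$-invariant by the fixed point argument below.

Choose a linear map from the span of $\Phi$ to $\RR^2$ under which non-proportional roots have non-proportional images. This orders the $2p$ elements of $\Phi$ circularly. Any $p$ consecutive elements are the indivisible roots of a positive system, and the first and the last of them are simple. For an interval $I$, let $U_I$ be generated by the $U_\beta$ with $\beta\in I$. If $I\cup\{\alpha\}$ is an interval of length at most $p$, then $U_\alpha$ normalizes $U_I$.

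Suppose that $\mu\in\M$ is $AU_I$-invariant, that $\alpha$ is as above, and that $\Lambda(s,\mu)>0$ for some $s\in A_\alpha$. Consider the set of $\mu'\in\M$ that are invariant under $s$ and $U_I$ and satisfy $\Lambda(s,\mu')\geq\Lambda(s,\mu)$. By~\ref{sec_susp}, it is compact, convex and preserved by the amenable group $AU_\alpha$. A fixed point is an $AU_{I\cup\{\alpha\}}$-invariant measure with $\Lambda\neq0$.

Start from the empty interval. As long as $|I|\leq p-2$, there are two non-proportional choices for $\alpha$. Their kernels generate $A$, so by subadditivity $\Lambda(\cdot,\mu)$ is non-zero on one of them. We can therefore continue until $|I|=p-1$. At that point $U_I$ is the unipotent radical of a proper parabolic subgroup. If $\Gamma$ is cocompact, $U_I$ is uniquely ergodic on $Y$~\cite{Veech,EP}. So in all cases $\mu$ is now over $\nu$.

Replace $\mu$ with an $A$-ergodic component for which $\Lambda\neq0$; it is still $U_I$-invariant and over $\nu$. Let $\alpha$ be adjacent to $I$. If $\Lambda(\cdot,\mu)$ is non-zero on $A_\alpha$, one more step gives an $AU^+$-invariant measure over $\nu$ with $\Lambda\neq0$. Otherwise $\mu$ is $G$-invariant by~\ref{sec_shear}(ii). Both cases contradict Theorem~\ref{sec_meas}.

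\subsection{}\label{sec_lip}
Bounds on derivatives give Lipschitz bounds. Write $\gamma$ as a word in the generators, and let $\gamma_i$ be its successive terminal segments. Suppose that $\|(D\gamma_i)^{\pm1}\|\leq B$ everywhere for all $i$. Let $\varrho\in q^{\ZZ}$ satisfy $\varrho<L^{-2}B^{-3}$. We claim that on the ball $|w|\leq\varrho$,
\begin{equation}\label{eq_lin}
\gamma_i(m+w)=\gamma_im+D\gamma_i(m)\big(w+e_i(w)\big),
\end{equation}
where $e_i$ is a power series without terms of degree less than two, whose Gauss norm on this ball is less than $\varrho$. Indeed, by~\eqref{eq_series}, $e_{i+1}-e_i$ has Gauss norm at most $B(LB\varrho)^2<\varrho$, and these errors do not accumulate in an ultrametric norm.

In particular, $\gamma$ is $B$-Lipschitz on balls of radius $\varrho$. It is therefore $O(B^3)$-Lipschitz on $M$.

\subsection{}\label{sec_T}
We prove Theorem~\ref{sec_main}. The space $Z$ of~\eqref{eq_b} is itself a compact analytic manifold with an analytic action of $\Gamma$. Present it as a union of unit balls in $F^n$. By~\ref{sec_average} and~\ref{sec_lip} applied to $Z$, the maps $\gamma^{\pm1}$ are $q^{r(\gamma)}$-Lipschitz on $Z$, with integers $0\leq r(\gamma)=o(\ell(\gamma))$. For a generator $\gamma$, the function $b(\gamma,\cdot)$ is locally constant. By the cocycle identity, it follows that for any $\gamma$ the function $b(\gamma,\cdot)$ is constant on balls of radius $e^{-o(\ell(\gamma))}$. It is also bounded by $O(\ell(\gamma))$.

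Let $Q_j$ be the orthogonal projection of $L^2(Z)$ onto the functions that are constant on balls of radius $q^{-j}$. Let $\mathscr H$ be the Hilbert space defined by
$$\|f\|_{\mathscr H}^2=\|f\|_2^2+\sum_{j\geq0}q^{2nj}\|f-Q_jf\|_2^2 .$$
Since $\|Q_{j+1}f-Q_jf\|_\infty\leq q^{n(j+1)/2}\|f-Q_jf\|_2$, the elements of $\mathscr H$ are bounded continuous functions. The operator $\pi(\gamma)f=f\circ\gamma^{-1}$ has norm at most $q^{nr(\gamma)/2}$ on $L^2(Z)$, and it maps the range of $Q_j$ into that of $Q_{j+r(\gamma)}$. Hence its norm on $\mathscr H$ is $e^{o(\ell(\gamma))}$. Likewise, $\|b(\gamma^{-1},\cdot)\|_{\mathscr H}\leq e^{o(\ell(\gamma))}$.

Thus~\ref{sec_quoted}(A) applies to the representation
$$\gamma\cdot(f,t)=\big(\pi(\gamma)f+t\,b(\gamma^{-1},\cdot),\ t\big)$$
on $\mathscr H\oplus\mathbf C$. We apply it to the sum of this representation and the trivial one. The approximating elements of $\mathbf C[\Gamma]$ then have total mass tending to~$1$, so the projection maps $(0,1)$ to an invariant vector $(f,1)$. This means that $b(\gamma^{-1},\cdot)=f-\pi(\gamma)f$. Hence $|b|\leq2\|f\|_\infty$, and the derivatives are bounded.

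Now~\ref{sec_lip} holds with one value of $B$ and $\varrho$ for all $\gamma$. So $\sup_\gamma|\gamma m-\gamma m'|$ is an invariant ultrametric, bi-Lipschitz equivalent to $|m-m'|$. The isometry group of a compact ultrametric space is profinite, whence~(i).

The balls of a sufficiently small radius for the new metric form a finite invariant partition that refines the partition into $\varrho$-balls. A finite index subgroup preserves each of its atoms, and hence each $\varrho$-ball. Let $\gamma$ belong to this subgroup. In~\eqref{eq_lin}, the map $w\mapsto w+e_i(w)$ is a bijection of the ball $|w|\leq\varrho$. So $D\gamma(m)$ preserves this ball, that is, it lies in $\mathrm{GL}_d(\O)$. Now~\eqref{eq_lin} gives~(ii).\qed

\subsection{}\label{sec_proofcor}
It remains to prove Corollary~\ref{sec_cor}. The variety, the generators of $\Gamma$, the fixed point $m$ and the eigenvalue $\lambda$ are all defined over a finitely generated subfield $\Bbbk_0$ of $\Bbbk$. Suppose that $\lambda$ is not integral over the prime ring.

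As in~\cite[Lemma~4.1]{Tits}, there is then an embedding of $\Bbbk_0$ into a non-Archimedean local field $F$ with $|\lambda|>1$. If $\lambda$ is algebraic, start from a finite place of $\QQ(\lambda)$ at which it is not integral. If not, start by sending $\lambda$ to a transcendental element of absolute value greater than~$1$. The embedding extends to $\Bbbk_0$ after a finite extension of the local field, because local fields have infinite transcendence degree.

The group $\Gamma$ acts analytically on the compact manifold $W(F)$, and the derivative of $\gamma^t$ at $m$ has the eigenvalue $\lambda^t$. This contradicts Theorem~\ref{sec_main}. So $\lambda$ is integral over the prime ring, and so is $\lambda^{-1}$ by the same argument for $\gamma^{-1}$.\qed

\begin{thebibliography}{99}

\bibitem{Abboud} M.~Abboud, \emph{Actions of nilpotent groups on complex algebraic varieties}, arXiv:2201.11004.

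\bibitem{AV} A.~Avila and M.~Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. \textbf{181} (2010), 115--189.

\bibitem{BFH1} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. \textbf{196} (2022), 891--940.

\bibitem{BFH2} \bysame, \emph{Zimmer's conjecture for actions of $\mathrm{SL}(m,\ZZ)$}, Invent. Math. \textbf{221} (2020), 1001--1060.

\bibitem{BFH3} \bysame, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, arXiv:2105.14541.

\bibitem{BRHW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. \textbf{196} (2022), 941--981.

\bibitem{CX} S.~Cantat and J.~Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. \textbf{220} (2018), 239--295.

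\bibitem{CD} G.~Choquet and J.~Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, C. R. Acad. Sci. Paris \textbf{250} (1960), 799--801.

\bibitem{EK} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups $G$}, Comm. Pure Appl. Math. \textbf{56} (2003), 1184--1221.

\bibitem{EP} R.~Ellis and W.~Perrizo, \emph{Unique ergodicity of flows on homogeneous spaces}, Israel J. Math. \textbf{29} (1978), 276--284.

\bibitem{Fisher} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, arXiv:0809.4849.

\bibitem{GC} S.~Gonen Cohen, \emph{Actions of lattices in $p$-adic and $S$-arithmetic groups on manifolds}, arXiv:2607.00697.

\bibitem{GK} M.~Guysinsky and A.~Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. \textbf{5} (1998), 149--163.

\bibitem{Lafforgue} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

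\bibitem{Ledrappier} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lyapunov exponents (Bremen, 1984), Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem{Mane} R.~Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 95--102.

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Raghunathan} M.~S.~Raghunathan, \emph{A proof of Oseledec's multiplicative ergodic theorem}, Israel J. Math. \textbf{32} (1979), 356--362.

\bibitem{Ratner} M.~Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. \textbf{165} (1990), 229--309.

\bibitem{Rokhlin} V.~A.~Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys \textbf{22} (1967), no.~5, 1--52.

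\bibitem{dlS} M.~de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. \textbf{223} (2019), 151--193.

\bibitem{Schreiber} S.~J.~Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations \textbf{148} (1998), 334--350.

\bibitem{Serre} J.-P.~Serre, \emph{Classification des vari\'et\'es analytiques $p$-adiques compactes}, Topology \textbf{3} (1965), 409--412.

\bibitem{Tits} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem{Veech} W.~A.~Veech, \emph{Unique ergodicity of horospherical flows}, Amer. J. Math. \textbf{99} (1977), 827--859.

\bibitem{Zimmer} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
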